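# Exact optimality of some continuous shrinkage priors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Continuous shrinkage priors are routinely used in place of point mass mixtures, although some of them, including the Bayesian lasso, are known to concentrate too slowly. We show that the fully Bayesian horseshoe, with an exponential prior on its global scale, loses nothing to first order in high-dimensional regression. For Gaussian designs with an unknown, well-conditioned covariance, its posterior satisfies an oracle inequality with sharp constants. No knowledge of the sparsity or the noise level is needed, and the size of the signal is unrestricted. Over $q$-sparse vectors the squared contraction radius is $\sigma_0^2\{(p/q)^{2q/n}-1\}$, which no procedure can improve. When $n$ is of order $q\log(p/q)$, the horseshoe is strictly better in the worst case than every symmetric convex penalization method, however tuned.

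## 1. Introduction

Sparse high-dimensional models are usually fitted by convex penalization or by Bayesian methods. Among the latter, point mass mixtures have a well developed rate theory [4, 5, 6]. Practitioners often prefer global-local scale mixtures of Gaussians [3], such as the horseshoe [2], which avoid a search over models. A basic question is how much statistical efficiency this choice costs.

Bhattacharya, Dunson, Pati and Pillai [1] showed that the cost can be serious: the Bayesian lasso misses the minimax rate for normal means even with a single signal. They left open the optimality of the fully Bayesian horseshoe, and pointed to regression as a further application. For normal means much has since been learned, including near-minimax rates [7], adaptation [8] and sharp constants [9, 10].

Less is known for regression with $p\ge n$. Song and Liang [11] obtain the squared rate $q\log p/n$, up to a constant, when $q\log p=o(n)$. They use a very small deterministic global scale and a bound on the signal, and they single out a fully Bayesian choice of the scale as a difficult problem. Han [12] obtains precise risk expansions for posterior means. His results use an oracle global scale, bounded signals and nearly orthogonal designs; for Gaussian designs his sufficient conditions include $q^2=o(n)$. On the frequentist side, SLOPE adaptively attains the sharp squared error $2\sigma_0^2q\log(p/q)/n$ for isotropic Gaussian designs with $q\log p=o(n)$ [13]; see also [14]. For smaller samples the minimax prediction risk grows exponentially in $q\log(p/q)/n$ [15].

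This paper makes two contributions. The main one, Theorem 3.1, is a sharp oracle inequality for the whole posterior under a fully Bayesian horseshoe. It allows correlated predictors, unknown variance, unbounded or non-sparse signals, and sample sizes that are an arbitrarily small multiple of $q\log(p/q)$. It implies adaptive minimaxity with the exact constant. The second, Theorem 4.2, shows that the lasso, SLOPE and all other symmetric convex penalties fall short of this benchmark when $n\asymp q\log(p/q)$. In that regime the comparison in [1] is reversed: the shrinkage prior is optimal and penalization is not.

The proof starts from the observation that a flat prior on the noise variance turns the likelihood into $\|y-X\beta\|^{2-n}$, a superharmonic function of the residual. The same function is familiar as Stein's harmonic prior [24]. Superharmonicity implies that a perturbation of $\beta$ which is uncorrelated with the current residual gains no likelihood on average. We combine this with prior mass arguments [25] and with three standard devices: an energy-increment stopping rule, decoupling by a random partition, and leaving one column out.

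We make no claim about the half-Cauchy prior on the global scale, about non-Gaussian designs, or about the cost of sampling from the posterior.

Results are stated in Sections 3 and 4. Section 5 collects auxiliary lemmata, and Section 6 contains the main proofs.

## 2. Preliminaries

We write $\|\cdot\|$ for the Euclidean norm, $\|v\|_\Sigma^2=v^{T}\Sigma v$, and $\|v\|_0$ for the number of non-zero entries of $v$. Let $\ell_0[q;p]=\{v\in\mathbb R^p:\|v\|_0\le q\}$. The vector $v_B$ agrees with $v$ on $B$ and vanishes elsewhere, and $v_{-j}$ is $v$ with its $j$th entry set to zero.

The data satisfy
$$y=X\beta_0+\sigma_0\epsilon,\qquad \epsilon\sim \mathrm N_n(0,I_n),\tag{1}$$
where the rows of $X$ are i.i.d. $\mathrm N_p(0,\Sigma)$ and independent of $\epsilon$. The noise level $\sigma_0>0$ is fixed. The covariance belongs to the class $\mathcal S_\kappa$ of matrices with eigenvalues in $[1/\kappa,\kappa]$, for a fixed $\kappa\ge1$. The loss $\|\beta-\beta_0\|_\Sigma^2$ is the excess prediction error.

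Limits are taken as $n\to\infty$. Positive constants $c,C$ may change from line to line and never depend on $n$, $p$, $\beta_0$ or $\Sigma\in\mathcal S_\kappa$.

## 3. Concentration properties of global-local posteriors

### 3.1. Motivation

We fit the model $y\sim\mathrm N_n(X\beta,\sigma^2I_n)$ with the prior
$$\beta_j\mid\psi_j,\tau\sim\mathrm N(0,\tau^2\psi_j/n),\qquad \psi_j\sim f,\qquad \tau\sim\mathrm{Exp}(ap),\qquad \sigma^2\sim\pi.\tag{2}$$
Here $a>0$ is fixed, $ap$ is the rate of the exponential, and $\sigma^2$ is independent of the other parameters, as advocated in [23]. The density $\pi$ is bounded, continuous and strictly positive on $(0,\infty)$. It may be improper, so both inverse-gamma and flat priors are allowed.

We assume that the density $h$ of the mixture $\int\mathrm N(0,\psi)f(\psi)\,d\psi$ satisfies
$$c/(1+x^2)\le h(x)\le C/x^2.\tag{3}$$
This holds for the Cauchy prior. By [2, Theorem 1], it also holds for the horseshoe, where $\sqrt{\psi_j}$ is half-Cauchy.

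Under (3), about $p\tau$ coefficients exceed $n^{-1/2}$. The prior on $\tau$ is therefore the continuous counterpart of the $\mathrm{Beta}(1,p+1)$ prior on the inclusion probability in [4]. Dimension-dependent priors on $\tau$ are also considered in [21, 22]. Nothing in (2) depends on $\beta_0$, $\sigma_0$ or $\Sigma$.

### 3.2. A sharp oracle inequality

For any $\beta_0\in\mathbb R^p$, define
$$\rho(\beta_0,\Sigma)=\min_{b\in\mathbb R^p}\left\{\log\Big(1+\frac{\|b-\beta_0\|_\Sigma^2}{\sigma_0^2}\Big)+\frac{2\|b\|_0}{n}\log\frac{ep}{\|b\|_0}\right\},\tag{4}$$
where the second term is zero at $b=0$.

**Theorem 3.1.** *Assume (1)–(3) and $p\ge n$. Let $\rho_n$ satisfy*
$$\log(ep)\le n\rho_n,\qquad n\rho_n=o(p),\qquad \rho_n=O(1),\tag{5}$$
*and put $s_n^2=\sigma_0^2(e^{\rho_n}-1)$. Then, for every $\eta>0$,*
$$\mathbb E\,\Pi\big(\|\beta-\beta_0\|_\Sigma^2>(1+\eta)s_n^2\mid y,X\big)\to0,\tag{6}$$
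$$\mathbb P\Big(\int\|\beta-\beta_0\|_\Sigma^2\,d\Pi(\beta\mid y,X)>(1+\eta)s_n^2\Big)\to0,\tag{7}$$
*uniformly over $\Sigma\in\mathcal S_\kappa$ and $\beta_0\in\mathbb R^p$ with $\rho(\beta_0,\Sigma)\le\rho_n$.*

By Jensen's inequality, the bound in (7) also holds for the loss of the posterior mean. The radius involves neither $\kappa$ nor the magnitude of the coefficients. In contrast, the oracle inequalities for tempered posteriors with heavy-tailed priors in [20] contain the logarithm of the signal size.

The theorem also covers approximate sparsity. For example, when $\Sigma=I$, thresholding $\beta_0$ gives, for every $k\in[1,p]$,
$$n\rho(\beta_0,I)\le 2k+\sum_j\min\{n\beta_{0j}^2/\sigma_0^2,\ 2\log(p/k)\}.$$

### 3.3. Concentration around sparse vectors

Write
$$r_n=\frac{2q\log(p/q)}{n}.$$

**Corollary 3.2.** *Let $p\ge n$, $1\le q=o(p)$ and $r_n=O(1)$. Then (6) and (7) hold with*
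$$s_n^2=\sigma_0^2(e^{r_n}-1)=\sigma_0^2\{(p/q)^{2q/n}-1\},$$
*uniformly over $\beta_0\in\ell_0[q;p]$ and $\Sigma\in\mathcal S_\kappa$.*

*Proof.* Take $b=\beta_0$ in (4) and $\rho_n=2q\log(ep/q)/n$. Then (5) holds and $e^{\rho_n}-1\sim e^{r_n}-1$. ∎

When $r_n\to0$, the squared radius is $(2+o(1))\sigma_0^2q\log(p/q)/n$. The corollary includes $q=1$, the sparsity at which the Bayesian lasso fails in [1].

## 4. Lower bounds in sparse regression

In this section $\Sigma=I$, and procedures may use the values of $q$ and $\sigma_0$. We first confirm that Corollary 3.2 cannot be improved.

**Proposition 4.1.** *Let $1\le q=o(p)$ and $r_n=O(1)$. For every $\eta>0$ and every sequence of possibly randomized estimators $\hat\beta$,*
$$\inf_{\beta_0\in\ell_0[q;p]}\mathbb P\big(\|\hat\beta-\beta_0\|^2\le(1-\eta)\sigma_0^2(e^{r_n}-1)\big)\to0.$$

A posterior draw is a randomized estimator, so no prior has a smaller contraction radius. For $q\log p=o(n)$ this bound is in [13]. In general it is a form of the all-or-nothing phenomenon of Reeves, Xu and Zadik [16]. We include a short proof covering the range we need, based on their area argument and the block codes of [17].

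We next turn to penalization. For $g:\mathbb R^p\to\mathbb R$, let $\mathcal B_g$ be the set of $b$ with $Xb\ne y$ that minimize $\|y-Xb\|^2+\lambda g(b)$ for some $\lambda>0$. The condition $Xb\neq y$ holds automatically, almost surely, if $g$ is minimized only at zero.

**Theorem 4.2.** *Let $1\le q=o(p)$ and $r_n\to r\in(0,\infty)$. Let $t_0>0$ satisfy $t_0^2/(1+t_0^2)<r$. There are $\beta_0\in\ell_0[q;p]$ such that, for every non-random sequence of convex, permutation invariant penalties $g$,*
$$\mathbb P\big(\|b-\beta_0\|\le\sigma_0t_0\ \text{ for some } b\in\mathcal B_g\big)\to0.$$

The theorem covers the lasso, elastic net and SLOPE with any data-driven choice of $\lambda$. For $r<1$ their worst-case squared error is at least $\sigma_0^2\,r/(1-r)$, which exceeds the horseshoe's $\sigma_0^2(e^r-1)$. For $r\ge1$ their worst-case error is unbounded, while that of the horseshoe stays finite. Barriers of this type for proportional $n,p,q$ are due to [18] for the lasso and [19] for general convex penalties.

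## 5. Auxiliary results

From now on $\sigma_0=1$. Rescaling to this case replaces $a$ by $a\sigma_0$ and $\pi$ by another admissible density. Put $\theta=\sqrt n\beta$, $\theta_0=\sqrt n\beta_0$, $N=n-2$ and
$$w(\theta)=y-\frac{X\theta}{\sqrt n},\quad D(\theta)=\|\theta-\theta_0\|_\Sigma^2,\quad R(\theta)=1+\frac{D(\theta)}n,\quad \mu(\theta)=\Sigma(\theta_0-\theta).$$
For fixed $\theta$ we have $w(\theta)\sim\mathrm N_n(0,R(\theta)I_n)$.

Until Step 8 of the proof of Theorem 3.1 we take $\pi\equiv1$. Integrating out $\sigma^2$, the posterior probability of a set $E$ of values of $(\tau,\theta)$ is $Z(E)/Z$, where
$$Z(E)=\int_E\mathcal L(\theta)\,d\Pi,\qquad \mathcal L(\theta)=\|w(\theta)\|^{-N},$$
and $Z$ is the integral over the whole space. It is finite almost surely, since $\mathbb EZ\le\mathbb E\|\epsilon\|^{-N}<\infty$.

Let $P_\tau$ and $E_\tau$ refer to the prior given $\tau$. The $\theta_j$ are then i.i.d. with a symmetric density $h_\tau$, and (3) gives
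$$\frac{c\tau}{\tau^2+x^2}\le h_\tau(x)\le\frac{C\tau}{x^2},\qquad P_\tau(|\theta_j|\ge t)\le E_\tau\min(\theta_j^2/t^2,1)\le\frac{C\tau}{t}.\tag{8}$$

The first lemma is a form of Newton's theorem.

**Lemma 5.1.** *Let $G\sim\mathrm N_n(0,I_n)$, $n\ge3$, $v\in\mathbb R^n$ and $s,z\ge0$.*

*(a) $\mathbb E\max(\|v+sG\|,z)^{-N}\le\max(\|v\|,z)^{-N}$.*

*(b) If $s,z>0$, $\|v\|\ge2z$ and $x=z^2/(2s^2)$, then*
$$\mathbb E\big[\|v+sG\|^{-N};\ \|v+sG\|\le z\big]\le z^{-N}x^{n/2}e^{-x}/\Gamma(n/2).$$

*Proof.* The function $\min(\|w\|^{2-n},z^{2-n})$ is superharmonic, so its spherical means do not exceed its value at the centre. This proves (a). For (b), the density of $v+sG$ is at most $(2\pi s^2)^{-n/2}e^{-x}$ on the ball of radius $z$. The integral of $\|w\|^{2-n}$ over that ball is $\pi^{n/2}z^2/\Gamma(n/2)$. ∎

**Lemma 5.2.** *Fix $\theta,\bar\theta\in\mathbb R^p$ and let $\delta=\langle\theta-\bar\theta,\mu(\bar\theta)\rangle/\{nR(\bar\theta)\}$.*

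*(a) We have $w(\theta)=(1-\delta)w(\bar\theta)+sG$, where $G$ is standard Gaussian and independent of $w(\bar\theta)$. Both $s$ and $|\delta|$ are at most $\|\theta-\bar\theta\|_\Sigma/\sqrt n$.*

*(b) $\mathbb E[\mathcal L(\theta)/\mathcal L(\bar\theta)]\le|1-\delta|^{-N}$. In particular, $\mathbb E[\mathcal L(\theta)/\mathcal L(\theta_0)]\le1$.*

*(c) For $0<u\le n/16$, with probability at least $1-4e^{-u}$,*
$$\Big|\log\frac{\mathcal L(\bar\theta)}{\mathcal L(\theta_0)}+\frac N2\log R(\bar\theta)\Big|\le C\sqrt{uD(\bar\theta)}.$$

*Proof.* The pairs $(w_i(\theta),w_i(\bar\theta))$ are i.i.d. centred Gaussian with covariance $(1-\delta)R(\bar\theta)$. Their differences have variance $\|\theta-\bar\theta\|_\Sigma^2/n=\delta^2R(\bar\theta)+s^2$. This gives (a), and (b) follows from Lemma 5.1(a) with $z=0$.

For (c), the sum and the difference of $w(\bar\theta)/\sqrt{R(\bar\theta)}$ and $\epsilon$ are independent. Hence
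$$\|w(\bar\theta)\|^2/R(\bar\theta)-\|\epsilon\|^2\overset d=2\sqrt{1-1/R(\bar\theta)}\;\langle G,G'\rangle\tag{9}$$
for independent standard Gaussian vectors $G,G'$. By Bernstein's inequality, this is at most $C\sqrt{uD(\bar\theta)}$ in absolute value, except with probability $2e^{-u}$. Both terms on the left exceed $n/2$, except with probability $2e^{-n/16}$. Taking logarithms gives (c). ∎

The next lemma gives upper and lower bounds that share the factor
$$\Lambda(\bar\theta)=\prod_j(1+\bar\theta_j^2)^{-1}.$$
Its cancellation is what removes any condition on the signal size.

**Lemma 5.3.** *Let $1\le d=o(p)$ and let $n$ be large.*

*(a) If $\bar\theta$ has support $S$ with $|S|\le d$, then for all $t\ge1$ and $\tau>0$,*
$$P_\tau(\|\theta_S-\bar\theta\|^2\le t^2d)\le\{C(1+\tau)t^2\}^d\Lambda(\bar\theta).$$

*(b) If $\|\bar\theta\|_0\le2d$, $\|w(\bar\theta)\|^2\ge n/2$ and all columns satisfy $\|X_j\|^2\le C_0n$, then, with $C$ depending on $C_0$,*
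$$Z\ge e^{-Cd}(d/p)^{\|\bar\theta\|_0}\Lambda(\bar\theta)\mathcal L(\bar\theta).$$

*Proof.* (a) Splitting according to whether $|\theta_j|\le|x|/2$ gives
$$E_\tau e^{-(\theta_j-x)^2/t^2}\le\min\{1,\ e^{-x^2/(4t^2)}+C\tau t/x^2\}\le\frac{C(1+\tau)t^2}{1+x^2}.$$
Multiply over $j\in S$ and apply Markov's inequality.

(b) The event $\tau\in[d/p,2d/p]$ has prior probability at least $e^{-Cd}$. For such $\tau$, (8) shows that the law of $\theta-\bar\theta$ dominates a product of symmetric measures on $[-1,1]$:

- If $\bar\theta_j\ne0$, use the uniform measure of total mass $c(d/p)/(1+\bar\theta_j^2)$.
- If $\bar\theta_j=0$, use the restriction of the prior. Its mass is at least $1-Cd/p$ and its second moment is at most $Cd/p$.

Under the normalized product, the mean of $\|w(\theta)\|^2$ is at most $\|w(\bar\theta)\|^2+Cd$. Jensen's inequality for $x\mapsto x^{-N/2}$ finishes the proof. ∎

**Lemma 5.4.** *Let $0<t\le J$. For any given dimension at most $J$, the number of integer vectors with at most $t$ non-zero entries and $\ell_1$ norm at most $J$ is at most $(CJ/t)^{2t}$.*

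*Proof.* There are at most $(eJ/t)^t$ supports and $2^t$ sign patterns. The absolute values are determined by their partial sums, for which there are at most $(eJ/t)^t$ choices. ∎

The last lemma collects two known results, needed only for Theorem 4.2.

**Lemma 5.5.** *Let the matrix $\Gamma$ and the vectors $G,G'$ have independent standard Gaussian entries.*

*(a) For a compact convex set $T$, put $m=\min_{x\in T}\|\Gamma x\|$ and $\xi=\min_{x\in T}(\|x\|\|G'\|-\langle G,x\rangle)$, where $G'$ has one entry for each row of $\Gamma$. For every real $u$,*
$$\mathbb P(m<u)\le2\mathbb P(\xi\le u),\qquad \mathbb P(m>u_+)\le2\mathbb P(\xi\ge u).$$

*(b) Let $P_K$ be the projection onto a closed convex set $K$, and let $t_*$ maximize*
$$t\mapsto\mathbb E\sup\{\langle G,b-v\rangle:b\in K,\ \|b-v\|\le t\}-t^2/2.$$
*Then $\mathbb E\|P_K(v+G)-v\|^2\le t_*^2+C(t_*^{3/2}+1)$.*

Part (b) is [27, Corollary 1.2]. Part (a) is Gordon's min-max inequality in the form given in [26], applied to $\min_x\max_{\|e\|=1}e^T\Gamma x$ and to $\min_{\|e\|=1}\max_xe^T\Gamma x$. In the second application, convexity shows that the min-max is at most $-m$ when $m>0$, while the min-max of the comparison process is at least $-\xi$.

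## 6. Proofs of results in Sections 3 & 4

### Proof of Theorem 3.1

It suffices to treat an arbitrary admissible sequence $(\beta_0,\Sigma)$. All inequalities below are for large $n$.

Define $d\in[1,p]$ and $L$ by
$$L=\log(ep/d),\qquad dL=n\rho_n.$$
By (5), $L\to\infty$, $dL\le Cn$ and $n\le p\le e^{dL}$. Since $p/d=e^{L-1}$, we also have $dL^k=o(p)$ for every fixed $k$.

Let $b$ attain the minimum in (4). Put $\theta^*=\sqrt n\,b$, $S=\mathrm{supp}(\theta^*)$ and $\Lambda=\Lambda(\theta^*)$. Then $|S|\le d$ and $D(\theta^*)\le CdL$, so that
$$\|\theta-\theta^*\|^2\le C\{D(\theta)+dL\}.\tag{10}$$

With probability tending to one, $\max_j\|X_j\|^2\le C_0n$, $\|\epsilon\|^2\le2n$ and $\|w(\theta^*)\|^2\ge n/2$. Lemma 5.3(b) and Lemma 5.2(c) with $u=\sqrt L$ then give, with probability tending to one,
$$\frac{Z}{\mathcal L(\theta_0)}\ge\Lambda\exp\Big\{-\frac n2\log R(\theta^*)-|S|\log\frac pd-o(dL)\Big\}\ge\Lambda e^{-(1/2+o(1))dL}.\tag{11}$$

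Put $W(\theta)=1+D(\theta)/(dL)$. Call a set $E$ *negligible* if $\int_EW\,d\Pi(\cdot\mid y,X)\to0$ in probability. Our goal is to show that
$$\{n\log R(\theta)>(1+\eta)dL\}\ \text{ is negligible for every }\eta>0.\tag{12}$$
Since $\rho_n$ is bounded, this implies both (6) and (7).

By (11) and Markov's inequality, $E$ is negligible if, for data events $\mathcal G$ with $\mathbb P(\mathcal G)\to1$,
$$\mathbb E\Big[1_{\mathcal G}\int_EW\,\frac{\mathcal L(\theta)}{\mathcal L(\theta_0)}\,d\Pi\Big]\le\Lambda e^{-(1/2+c)dL}.\tag{13}$$
For non-random $E$, Lemma 5.2(b) shows that it is enough to have
$$\int_EW\,d\Pi\le\Lambda e^{-(1/2+c)dL}.\tag{14}$$

After some crude bounds in Step 1, Step 2 reduces (12) to covering the posterior by $e^{o(dL)}$ balls of squared radius $o(dL)$. Steps 3 to 7 construct the cover.

**Step 1. Crude bounds.** We have
$$\mathbb E\mathcal L(\theta)=\frac{(2R(\theta))^{-N/2}}{\Gamma(n/2)}\le e^{Cn}(nR(\theta))^{-N/2},$$
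while $\mathcal L(\theta_0)\ge(2n)^{-N/2}$ with probability tending to one. The prior mean of $(1+\tau)^{2d}$ is at most $2$. Thus (10) and Lemma 5.3(a) give
$$\Pi(R\le2^{i+1})\le\Lambda(C2^in/d)^d\le\Lambda e^{Cn}2^{id},\qquad i\ge0.\tag{15}$$
Sum over the shells $2^i\le R<2^{i+1}$, using $W\le nR$ and $d=o(n)$. By (13), $\{R>C_1\}$ is negligible for a large constant $C_1$.

On $\{R\le C_1\}$ we have $W\le Ce^{dL}$. If $F$ is determined by $(\tau,\theta_{S^c})$, then Lemma 5.3(a), the bound $n\le p$ and the Cauchy–Schwarz inequality give
$$\int_{F\cap\{R\le C_1\}}W\,d\Pi\le\Lambda e^{CdL}\,\Pi(F)^{1/2}.$$
Now $\Pi(\tau>dL^2/p)=e^{-adL^2}$. For $\tau\le dL^2/p$, integrating the tail bound in (8) gives $E_\tau\min(|\theta_j|,1)\le CdL^3/p$, and hence
$$E_\tau\exp\sum_{j\notin S}\min(|\theta_j|,1)\le e^{CdL^3}.$$
By (14), for a large enough $C$ the complement of
$$\Theta_1=\Big\{R\le C_1,\ \ \tau\le dL^2/p,\ \ \sum_{j\notin S}\min(|\theta_j|,1)\le CdL^3\Big\}$$
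is negligible.

**Step 2. From covering to concentration.**

*Claim. Let $H\to\infty$. Suppose a non-random set $E\subset\Theta_1$ has its $\theta$-values covered by at most $e^H$ Euclidean balls of radius $\sqrt H$. Then, for each $\eta\in(0,1)$, there is $C_\eta$ such that*
$$E\cap\{n\log R>(1+\eta)dL+C_\eta H\}\ \text{ is negligible.}\tag{16}$$

We may assume $H\le cn$ with $c$ small, since otherwise the set is empty for large $C_\eta$. Assign to each $\theta$ the centre $\bar\theta$ of a ball containing it. Then $|\delta|\le1/2$, and
$$|1-\delta|^{-N}\le e^{C\sqrt{HD(\bar\theta)}},\qquad |D(\bar\theta)-D(\theta)|\le C\{\sqrt{HD(\theta)}+H\}.$$

Let $\mathcal G$ be the event that Lemma 5.2(c), with $u=2H$, holds at all centres. Then $\mathbb P(\mathcal G)\to1$. On $\Theta_1$ we have $D\le Cn\log R$, so Lemma 5.2(b) yields
$$\mathbb E\Big[1_{\mathcal G}\frac{\mathcal L(\theta)}{\mathcal L(\theta_0)}\Big]\le R(\theta)^{-N/2}e^{C\sqrt{HD(\theta)}+CH}\le\exp\Big\{-\Big(\frac12-\frac\eta{20}\Big)n\log R(\theta)+C'_\eta H\Big\}.$$

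For $i\ge dL$, consider the slice $\Theta_1\cap\{i\le n\log R<i+1\}$. By (10) and Lemma 5.3(a), its prior mass is at most $\Lambda(Ci/d)^d=\Lambda e^{o(i)}$. On it, $W\le Ci$. Summing over the slices verifies (13) for large $C_\eta$, and proves the claim.

As a first application, round the coordinates of $\theta\in\Theta_1$ towards zero to integers. The squared error is at most $CdL^3$. After subtracting the rounded $\theta^*$, the result has at most $CdL^3$ non-zero entries and $\ell_1$ norm at most $Cp$. Here we used (10) and $|x|\le\min(|x|,1)+x^2$. By Lemma 5.4 the claim applies with $H=CdL^4$. Hence the complement of
$$\Theta_2=\Theta_1\cap\{D\le dL^5\}$$
is negligible.

**Step 3. Extracting the part of $\theta$ linked to the signal.** Put $\Delta=dL^6$ and $\nu=L^{-14}$. Let $\theta^\circ$ be $\theta$ rounded coordinatewise towards zero to the grid $\nu\mathbb Z$. On $\Theta_2$, for every $A\supset S$,
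$$\|\theta-\theta^*\|^2,\ \ \|\theta-\theta^*\|_1,\ \ \|\mu(\theta_A)\|^2,\ \ \|\mu(\theta^\circ_A)\|^2\ \le\ CdL^5\le\Delta.\tag{17}$$
Moreover, $\|\theta-\theta^\circ\|^2\le d\nu^2+\nu\|\theta_{S^c}\|_1\le\nu\Delta$.

For $\theta$ in $\Theta_2$, define
$$A_0=S,\qquad A_{i+1}=A_i\cup\{j:|\mu_j(\theta^\circ_{A_i})|>\nu\}.$$
The increments are disjoint subsets of $S^c$, and $\|\theta_{S^c}\|^2\le\Delta$. There is therefore a first $i<\lceil1/\nu\rceil$ with $\|\theta_{A_{i+1}\setminus A_i}\|^2\le\nu\Delta$. Set $A=A_i$ and $\bar\theta=\theta_A^\circ$, and call $(A,\bar\theta)$ the *label* of $\theta$.

Splitting an inner product over $A_i$, $A_{i+1}\setminus A_i$ and $A_{i+1}^c$ gives
$$|\langle\theta-\bar\theta,\mu(\bar\theta)\rangle|\le2\sqrt\nu\,\Delta+\nu\Delta\le d.$$
By Lemma 5.2(b),
$$\mathbb E[\mathcal L(\theta)/\mathcal L(\bar\theta)]\le e^{2d}.\tag{18}$$

We next count labels. List the integers $\{\theta_j^\circ-(\theta^*)^\circ_j\}/\nu$ for $j\in A$, stage by stage, and by increasing index within each stage. This list and the number $i$ determine the label, because each $A_{k+1}$ can be computed from the entries on $A_k$.

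Each stage adds at most $\Delta/\nu^2$ indices. The length and the $\ell_1$ norm of the list are thus at most $dL^{49}$. If $\bar\theta$ has $m$ non-zero entries outside $S$, the list has at most $m+d$ non-zero entries. Padding with zeros and applying Lemma 5.4, we find at most $L^{C(m+d)}$ such labels.

By Lemma 5.3(a) and (8), the part of $\Theta_2$ carrying one such label has prior mass at most $\Lambda L^{Cd}(CL^{16}e^{-L})^m$. The total over $m>d$ is at most $\Lambda e^{-(1-o(1))dL}$. Since $W\le2L^4$ on $\Theta_2$, this part is negligible by (14).

Let $\Theta_3$ be the rest of $\Theta_2$. It has at most $L^{Cd}$ labels, all with $\|\bar\theta\|_0\le2d$.

**Step 4. Outside $A$, the posterior is dominated by the prior.** Let $\mathcal G$ be the event that $\max_j\|X_j\|^2\le C_0n$ and that $\|w(\bar\theta)\|^2\ge n/2$ for all these labels. Since $d\log L=o(n)$, we have $\mathbb P(\mathcal G)\to1$.

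For $\tau\le dL^2/p$, (8) gives
$$P_\tau(\theta_A^\circ=\bar\theta)\le(CL^{16}d/p)^{\|\bar\theta\|_0}\Lambda(\bar\theta).$$
Compare this with Lemma 5.3(b) at the same point $\bar\theta$, and use (18). If $E\subset\Theta_3$ is the set with label $(A,\bar\theta)$, we obtain for every non-random $F$
$$\mathbb E[1_{\mathcal G}\Pi(E\cap F\mid y,X)]\le L^{Cd}\int\sup_{\theta_A}P_\tau(F\cap\Theta_2\mid\theta_A)\,d\Pi(\tau).\tag{19}$$
Consequently, for a large constant $C_2$, we may discard from each label any event for which the integral in (19) is at most $L^{-C_2d}$. The union of the discarded sets is negligible.

Put $M=L^{1/4}$, $\bar\tau=d\log^2L/p$ and $U=\{j\notin A:|\theta_j|>M\}$. Call $j$ *isolated* if $|\mu_j(\theta_{-j})|\le1/L$. We show that each of the following may be assumed:

1. $\tau\le\bar\tau$.
2. $\sum_{j\notin A}\min(\theta_j^2,M^2)\le M^2d\log^2L$.
3. $|U|\le C_3d$, for a large constant $C_3$.
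4. At most $d/\sqrt L$ elements of $U$ are not isolated.

Property 1 fails with prior probability $e^{-ad\log^2L}$. Now fix $\tau\le\bar\tau$ and $\theta_A$. By (8),
$$E_\tau\exp\sum_{j\notin A}\min(\theta_j^2/M^2,1)\le e^{Cp\bar\tau/M}\le e^d,$$
so property 2 fails with probability at most $e^{d-d\log^2L}$.

A binomial variable with mean at most $m_0$ exceeds $t>m_0$ with probability at most $(em_0/t)^t$. The mean of $|U|$ is at most $CdL^{-1/4}\log^2L$. Hence property 3 fails with probability at most $L^{-C_3d/5}$.

For property 4, split $A^c$ into $J_1$ and $J_2$ by independent fair coins, and put
$$v^{(k)}=\tfrac12\mu(\theta_A)-\Sigma\theta_{J_k},\qquad k=1,2.$$
Call $j\in U\cap J_{3-k}$ *exposed* if $|v_j^{(k)}|>1/(2L)$. The two numbers
$$\tfrac12\mu_j(\theta_A)-\sum_{l\in J_k\setminus\{j\}}\Sigma_{jl}\theta_l,\qquad k=1,2,$$
add up to $\mu_j(\theta_{-j})$ and do not depend on the coin of $j$. Each non-isolated $j\in U$ is therefore exposed with probability at least $1/2$. It follows that, with probability at least $1/3$, at least a quarter of them are exposed. If property 4 fails, one of the two parts then contains more than $d/(8\sqrt L)$ exposed indices.

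Now fix the partition and condition on $\theta_{J_k}$, which determines $v^{(k)}$. By (17), membership of $\Theta_2$ requires $\|v^{(k)}\|^2\le\Delta$. At most $4dL^8$ indices of $J_{3-k}$ can then be exposed. They belong to $U$ independently, each with probability at most $C\bar\tau/M\le e^{-L}$. By the binomial bound, more than $d/(8\sqrt L)$ of them do so with probability at most $e^{-d\sqrt L/10}$. Averaging over partitions, the prior probability that $\Theta_2$ holds and property 4 fails is at most $6e^{-d\sqrt L/10}$.

All four bounds are small enough for (19). Let $\Theta_4\subset\Theta_3$ be the set where properties 1–4 hold. Its complement is negligible.

**Step 5. A first cover, and a lower bound on the residual.** On $\Theta_4$, put $\tilde\theta=\theta^\circ_{A\cup U}$. Property 2 gives
$$\|\theta-\tilde\theta\|^2\le2d\sqrt L\log^2L.\tag{20}$$
Since $\|\theta^\circ_U\|_1/\nu\le\Delta/\nu\le p$, Lemma 5.4 shows that the number of values of $\tilde\theta$ with $|U|\le t$ is at most
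$$L^{Cd}(Cp/t)^{2t}.\tag{21}$$
With $t=C_3d$, this is at most $e^{CdL}$. By (16), $\{D>CdL\}$ is negligible for large $C$. As $W$ is bounded off this set, any set whose posterior probability tends to zero in probability is negligible.

We have $dL\le Cn$ and $\mathbb P(\chi_n^2\le xn)\le(ex)^{n/2}$. Hence, for $z=c\sqrt n$ with $c$ small, all values of $\tilde\theta$ satisfy $\|w(\tilde\theta)\|\ge4z$ on an event $\mathcal G$ with $\mathbb P(\mathcal G)\to1$.

By (20), the decomposition of $w(\theta)$ around $\tilde\theta$ in Lemma 5.2(a) has $s,\delta=o(1)$, uniformly on $\Theta_4$. Lemma 5.1(b) therefore gives
$$\mathbb E[1_{\mathcal G}\mathcal L(\theta);\ \|w(\theta)\|\le z]\le n^{-N/2}e^{-nK_n},\qquad K_n\to\infty.$$
If $s=0$, the left side is zero. By (13) and (15), the set $\{\|w(\theta)\|\le z\}$ is negligible.

**Step 6. Few large coordinates are isolated.** The factor $L^{Cd}$ in (19) is too large to give $|U|=o(d)$. We avoid it by treating one column at a time. Fix $j$ and let
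$$B=\{(\tau,\theta_{-j}):\tau\le\bar\tau,\ |\mu_j(\theta_{-j})|\le1/L\},$$
$$E_j=\{(\tau,\theta_{-j})\in B,\ |\theta_j|>M,\ \|w(\theta)\|>z\}.$$
We may assume $\Pi(B)>0$.

Write $X=X_j\Sigma_{j\cdot}/\Sigma_{jj}+X^\perp$. The matrix $X^\perp$ is independent of $X_j$, and its $j$th column vanishes. Hence
$$w(\theta)=w^\perp+\frac{vX_j}{\sqrt n},\qquad w^\perp=\epsilon-\frac{X^\perp(\theta-\theta_0)}{\sqrt n},\qquad v=\frac{\mu_j(\theta_{-j})}{\Sigma_{jj}}-\theta_j,$$
where $w^\perp$ does not depend on $\theta_j$ or $X_j$.

Condition on $(\epsilon,X^\perp)$, and put
$$\phi(w)=\max(\|w\|,z)^{-N},\qquad Z^\perp=\int_B\phi(w^\perp)\,d\Pi.$$
Lemma 5.1(a) and (8) give
$$\mathbb E[Z(E_j)\mid\epsilon,X^\perp]\le C(\bar\tau/M)Z^\perp.\tag{22}$$

For a lower bound on $Z$, restrict to $B$ and to $|\theta_j|\le1/L$. Given $\tau\le\bar\tau$, the latter event has prior probability at least $1/2$. On this region $|v|\le C/L$, and
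$$\log\frac{\phi(w^\perp)}{\phi(w(\theta))}\le\frac N2\cdot\frac{2|v||\langle w^\perp,X_j\rangle|/\sqrt n+v^2\|X_j\|^2/n}{\max(\|w^\perp\|,z)^2}\le C\Big(\frac{|\zeta|}L+\frac{\|X_j\|^2}{nL^2}\Big),$$
where $\zeta=\langle w^\perp,X_j\rangle/\|w^\perp\|\sim\mathrm N(0,\Sigma_{jj})$.

For each $\theta$, the right side exceeds $1$ with probability at most $Ce^{-cL^2}$. Apply Markov's inequality to the fraction of the region, weighted by $\phi(w^\perp)\,d\Pi$, on which this happens. Since $\mathcal L(\theta)\ge\phi(w(\theta))$, we obtain $Z\ge Z^\perp/(4e)$, except with probability $Ce^{-cL^2}$.

Together with (22), this gives
$$\sum_{j=1}^p\mathbb E\,\Pi(E_j\mid y,X)\le Cp\big(\bar\tau/M+e^{-cL^2}\big)\le CdL^{-1/4}\log^2L.$$
The posterior probability that more than $dL^{-1/8}$ of the events $E_j$ occur thus tends to zero in probability.

**Step 7. The final cover.** By property 4 and Steps 5 and 6, the non-random set
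$$\Theta_5=\Theta_4\cap\{|U|\le2dL^{-1/8}\}$$
has negligible complement. By (20) and (21), the claim of Step 2 applies to $\Theta_5$ with $H=CdL^{7/8}=o(dL)$. This proves (12) when $\pi\equiv1$.

**Step 8. General $\pi$.** By (11) and (15), the set $\{R\le C_1,\ \|w(\theta)\|^2>Cn\}$ is negligible for large $C$. Together with Step 5, this confines $\|w(\theta)\|^2/n$ to a fixed compact subset of $(0,\infty)$.

Under the flat prior, $\sigma^2$ given $\theta$ and the data has the law of $\|w(\theta)\|^2/\chi^2_N$. Thus $\sigma^2$ also lies in a fixed compact set, with posterior probability tending to one. On that set $\pi\ge c$, and $\pi\le C$ everywhere. With probability tending to one, the posterior under $\pi$ is therefore at most a constant times the posterior under the flat prior. Negligible sets remain negligible, and (12) holds in general. ∎

### Proof of Proposition 4.1

Fix $\gamma>0$. Put $m=\lfloor p/q\rfloor$, $H=q\log m$ and $n'=\lceil(1+\gamma)n\rceil$, and define $V$ by $\log(1+V)=2H/n'$. Take $q$ disjoint blocks of $m$ coordinates. Draw $\beta_0$ by placing the value $\sqrt{V/q}$ at an independent uniform position in each block.

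We first show that $n'$ observations leave little entropy in $\beta_0$. Let $\varphi_v$ be the $\mathrm N_{n'}(0,vI)$ density. The conditional entropy equals
$$\mathbb E\log\sum_b\varphi_1(y-Xb)/\varphi_1(\epsilon),$$
where $b$ runs over the support of the prior.

Group the $b$ by the set $B$ of blocks in which they differ from $\beta_0$, and put $V_B=V|B|/q$. Averaging over the columns outside the support of $\beta_0$ turns $\varphi_1(y-Xb)$ into $\varphi_{1+V_B}(\epsilon+X\beta_{0,B})$. Concavity of the logarithm gives $m^{|B|}(1+V_B)^{-n'/2}\le1$. By Jensen's inequality, the conditional entropy is at most $\mathbb E\log\sum_Be^{\xi_B}$, where
$$2\xi_B=\|\epsilon\|^2-\frac{\|\epsilon+X\beta_{0,B}\|^2}{1+V_B}.$$

As in (9), for $0<t\le1/2$,
$$\mathbb Ee^{t\xi_B}=\Big(1-\frac{t^2V_B}{1+V_B}\Big)^{-n'/2}\le e^{2t^2H}.$$
Taking $t=(\log m)^{-1/2}$ gives
$$\mathbb E\log\sum_Be^{\xi_B}\le\frac1t\log\sum_B\mathbb Ee^{t\xi_B}\le\frac{q\log2}t+2tH=o(H).$$
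So $n'$ observations carry information $(1-o(1))H$ about $\beta_0$.

Let $V_i\le V$ be the Bayes risk from $i$ observations, which is non-increasing in $i$. By the Gaussian maximum entropy bound, observation $i+1$ adds information at most $\frac12\log(1+V_i)$. Therefore
$$(1-o(1))\,n'\log(1+V)\le n\log(1+V)+(n'-n)\log(1+V_n).$$
As $V$ is bounded, $V_n\sim V$. The posterior mean from $n$ observations thus has expected squared norm $V-V_n=o(V)$.

Projecting $\hat\beta$ onto $\{b\ge0,\ \|b\|^2\le V\}$ can only reduce its loss. After projection, $\langle\hat\beta,\beta_0\rangle$ is non-negative and has mean $o(V)$. Hence $\|\hat\beta-\beta_0\|^2\ge V(1-o_P(1))$. For small $\gamma$ we have $V\ge(1-\eta/2)(e^{r_n}-1)$, which proves the proposition. ∎

### Proof of Theorem 4.2

Choose $\gamma<\sqrt r$ and $t_0<t_1<t_2<\gamma\sqrt{1+t_1^2}$, and put $v=t_2/\gamma$. Let $\beta_0$ have $q$ entries equal to $t_2/\sqrt q$ and the rest zero.

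Consider a sublevel set $K$ of $g$ at distance $d_K\le t_0$ from $\beta_0$. For $t\ge d_K$, let $K_t=\{b\in K:\|b-\beta_0\|\le t\}$ and define
$$\omega_K(t)=\mathbb E\max_{b\in K_t}\frac{\langle G,b-\beta_0\rangle}{\sqrt n},\quad F_K(t)=\sqrt{1+t^2}-\omega_K(t),\quad m_K(t)=\min_{b\in K_t}\frac{\|y-Xb\|}{\sqrt n}.$$
The function $\omega_K$ is non-negative and concave.

We first bound its slope from below. In the sequence model $\beta_0+vG/\sqrt n$, the non-zero means have standardized height
$$u=\gamma\sqrt{n/q}\le(1-c)\sqrt{2\log m},\qquad m=\lfloor p/q\rfloor.$$
Under the block prior of the previous proof, the posterior weight of the true position in a block is at most $\exp\{u(u+G_1-\max_{2\le j\le m}G_j)\}$. This tends to zero in probability, so the Bayes risk is $(1-o(1))t_2^2$.

By permutation invariance, the projection $P_K$ has the same risk at every point of the prior's support. Lemma 5.5(b) then shows that the maximizer of $v\omega_K(t)-t^2/2$ exceeds $t_1$ for large $n$, uniformly in $K$. By concavity, the slopes of $\omega_K$ on $[d_K,t_1]$ are at least $t_1/v>t_1/\sqrt{1+t_1^2}$. Thus $F_K$ decreases on this interval, and for a fixed $\eta>0$,
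$$F_K(t_1)\le F_K(t_0)-4\eta.\tag{23}$$

Apply Lemma 5.5(a) to $\Gamma=(\epsilon,X)$ and $T=\{(1,\beta_0-b):b\in K_t\}$, with $t\in\{t_0,t_1\}$. Gaussian concentration at a finite grid of radii, with monotonicity between grid points, gives
$$\xi/\sqrt n=\min_{d_K\le s\le t}F_K(s)+o_P(1)=F_K(t)+o_P(1),$$
uniformly in $K$.

Since $F_K(t_0)\le\sqrt{1+t_0^2}$, the sublevel sets fall into a bounded number of groups. Group $0$ has $F_K(t_0)\le\eta$, and group $i\ge1$ has $i\eta<F_K(t_0)\le(i+1)\eta$. By (23) and Lemma 5.5(a), each $K$ in group $i$ satisfies, with probability tending to one uniformly,
$$m_K(t_1)\le(i-2)_+\eta,\qquad m_K(t_0)\ge(i-1)\eta.$$
Within a group, the events on which either inequality fails are nested, because the sets $K$ are nested. The inequalities therefore hold simultaneously for all $K$ with probability tending to one. On that event, every $K$ has $m_K(t_1)=0$ or $m_K(t_1)<m_K(t_0)$.

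Suppose that $b\in\mathcal B_g$ and $\|b-\beta_0\|\le t_0$. Then $b$ minimizes the residual norm over $K=\{g\le g(b)\}$, so $m_K(t_0)=m_K(t_1)>0$. This is impossible on the event just described. ∎

## References

[1] A. Bhattacharya, D. B. Dunson, D. Pati, N. S. Pillai, Sub-optimality of some continuous shrinkage priors, Stochastic Process. Appl. 126 (2016).

[2] C. M. Carvalho, N. G. Polson, J. G. Scott, The horseshoe estimator for sparse signals, Biometrika 97 (2010).

[3] N. G. Polson, J. G. Scott, Shrink globally, act locally: sparse Bayesian regularization and prediction, Bayesian Statistics 9 (2010).

[4] I. Castillo, A. van der Vaart, Needles and straw in a haystack, Ann. Statist. 40 (2012).

[5] I. Castillo, J. Schmidt-Hieber, A. van der Vaart, Bayesian linear regression with sparse priors, Ann. Statist. 43 (2015).

[6] C. Gao, A. van der Vaart, H. Zhou, A general framework for Bayes structured linear models, Ann. Statist. 48 (2020).

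[7] S. van der Pas, B. Kleijn, A. van der Vaart, The horseshoe estimator: posterior concentration around nearly black vectors, Electron. J. Stat. 8 (2014).

[8] S. van der Pas, B. Szabó, A. van der Vaart, Adaptive posterior contraction rates for the horseshoe, Electron. J. Stat. 11 (2017).

[9] P. Ghosh, A. Chakrabarti, Asymptotic optimality of one-group shrinkage priors in sparse high-dimensional problems, Bayesian Anal. 12 (2017).

[10] Q. Song, Bayesian shrinkage towards sharp minimaxity, Electron. J. Stat. 14 (2020).

[11] Q. Song, F. Liang, Nearly optimal Bayesian shrinkage for high-dimensional regression, Sci. China Math. 66 (2023).

[12] D. Han, Higher-order risk comparisons of oracle-calibrated global-local priors, arXiv:2610.24352.

[13] W. Su, E. Candès, SLOPE is adaptive to unknown sparsity and asymptotically minimax, Ann. Statist. 44 (2016).

[14] Y. Guo, S. Ghosh, H. Weng, A. Maleki, A note on the minimax risk of sparse linear regression, arXiv:2405.05344.

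[15] N. Verzelen, Minimax risks for sparse regressions: ultra-high dimensional phenomenons, Electron. J. Stat. 6 (2012).

[16] G. Reeves, J. Xu, I. Zadik, The all-or-nothing phenomenon in sparse linear regression, arXiv:1903.05046.

[17] A. Joseph, A. Barron, Least squares superposition codes of moderate dictionary size are reliable at rates up to capacity, IEEE Trans. Inform. Theory 58 (2012).

[18] D. Donoho, A. Maleki, A. Montanari, The noise-sensitivity phase transition in compressed sensing, IEEE Trans. Inform. Theory 57 (2011).

[19] M. Celentano, A. Montanari, Fundamental barriers to high-dimensional regression with convex penalties, Ann. Statist. 50 (2022).

[20] A. Dalalyan, A. Tsybakov, Aggregation by exponential weighting, sharp PAC-Bayesian bounds and sparsity, Mach. Learn. 72 (2008).

[21] J. Piironen, A. Vehtari, Sparsity information and regularization in the horseshoe and other shrinkage priors, Electron. J. Stat. 11 (2017).

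[22] P. S. Zhai, V. Ročková, Horseshoe predictive inference, arXiv:2604.16661.

[23] G. Moran, V. Ročková, E. George, Variance prior forms for high-dimensional Bayesian variable selection, Bayesian Anal. 14 (2019).

[24] C. Stein, Estimation of the mean of a multivariate normal distribution, Ann. Statist. 9 (1981).

[25] S. Ghosal, J. K. Ghosh, A. van der Vaart, Convergence rates of posterior distributions, Ann. Statist. 28 (2000).

[26] C. Thrampoulidis, S. Oymak, B. Hassibi, Regularized linear regression: a precise analysis of the estimation error, Proc. Conference on Learning Theory (2015).

[27] S. Chatterjee, A new perspective on least squares under convex constraint, Ann. Statist. 42 (2014).
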